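\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\CH}{\mathrm{CH}}

\begin{document}

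\title[Irreducible groups and Heisenberg groups]{Retract rationality at a prime of quotients by irreducible linear groups and Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a generically free representation of a complex linear algebraic group $G$ and let $p$ be a prime. We prove that $V/G$ is $p$-retract rational if $G$ is an extraspecial $p$-group of any order, and also if $G$ is connected, $V$ is irreducible, $p^2\nmid n$ for every simple factor of type $A_{n-1}$, and $p$ is not a torsion prime of the other factors (Theorem \ref{tA}). For irreducible representations of products of groups $\SL_n(\CC)$ with $n$ squarefree, this gives an integral decomposition of the diagonal and the vanishing of unramified cohomology in all positive degrees. The proof rests on a chain lemma for relations of arbitrary length between symbol algebras (Theorem \ref{tB}), which also yields a short proof that the norm residue homomorphism is injective in degree two.
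\end{abstract}

\section{Introduction}

A central question of invariant theory is whether the quotient $V/G$ of a complex representation of a linear algebraic group is rational, or at least stably rational. If $V$ is generically free and $G$ is special, like $\SL_n(\CC)$ or the affine group treated in \cite{BBB}, then stable rationality is automatic, and the difficulty lies in removing the auxiliary variables. But the group which acts effectively on an irreducible representation of $\SL_{n_1}(\CC)\times\dots\times\SL_{n_m}(\CC)$ is usually not special. Its torsors give tuples of central simple algebras whose Brauer classes satisfy one linear relation. For the tensor space $(\CC^p)^{\otimes m}$, after a field extension of degree prime to $p$, this is a relation
\begin{equation}\label{fRelation}
(a_1,b_1)+\dots+(a_m,b_m)=0
\end{equation}
between symbol algebras of degree $p$. The same relation governs Noether's problem for the extraspecial (Heisenberg) groups of order $p^{2m+1}$. So one would like to parametrize the solutions of \eqref{fRelation} with $m$ fixed. The Merkurjev--Suslin theorem \cite{Me-Su} does not do this: it derives \eqref{fRelation} from Steinberg relations, but by way of longer sums.

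We show that, after an extension of degree prime to $p$, the relation \eqref{fRelation} can always be derived without making the sum longer, see Theorem \ref{tB}. It follows in Theorem \ref{tA} that the quotients above, and many others, are $p$-retract rational in the sense of Merkurjev \cite{Me20}. When this holds for all $p$, neither unramified cohomology nor the Chow group of zero-cycles can distinguish $V/G$ from a rational variety. This is the case for all finite groups with abelian or extraspecial Sylow subgroups, and for all generically free irreducible representations of connected groups whose simple factors have type $A_{n-1}$ with $n$ squarefree.

For connected groups, Bogomolov \cite{Bo87} proved that the unramified Brauer group of $V/G$ vanishes, and Merkurjev \cite{Me16} that there is no unramified cohomology of degree three and odd order. Retract rationality for the single factor $\PGL_p(\CC)$ is due to Saltman \cite{Sa84b}. For odd $p$, the invariant fields of extraspecial groups are known to be rational in order $p^3$ \cite{Ch-Ka} and in order $3^5$ \cite{CHHK}. The result closest to ours is Rost's chain lemma (see \cite{Ha-We}), which compares two presentations of one symbol and so concerns the case $m=2$ of \eqref{fRelation}. We take from Rost the towers of projective bundles, and the principle that an intersection number prime to $p$ forces a rational point. Isotropy of norm-like forms was used to shorten sums of symbols by Matzri \cite{Mat}. Two further steps let us treat every $m$. A splitting of the algebra forces an identity between Chern classes of degree $p^m-1$, and Dickson's theorem shows that in so low a degree the identity must fail on some tower.

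We stress that we do not prove stable rationality, or even retract rationality, of these quotients. The case of a factor $\SL_n(\CC)$ with $p^2\mid n$, which includes the centres of the generic division algebras of such degrees, is also left open.

\section{Preliminaries}\label{sPrelim}

We fix a prime $p$. Groups and varieties are defined over $\CC$ unless another field is named, and $V/G$ denotes a birational model of $\CC(V)^G$.

\begin{itemize}
\item[(A)]
A field $F$ is \emph{$p$-special} if the degree of every finite extension is a power of $p$. Every field has a $p$-special extension which is a union of finite extensions of degree prime to $p$ \cite[\S 101]{EKM}. On a variety over a $p$-special field, a closed point is either rational or of degree divisible by $p$.

\item[(B)]
A variety $X$ is \emph{$p$-retract rational} \cite{Me20} if there are an open set $Y\subset\Aff^N$ and a morphism $Y\to X$ whose generic fibre has a closed point of degree prime to $p$. This is a birational property, and stably rational varieties have it for every $p$.

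\begin{lemma}\label{lDiagonal}
Let $X$ be smooth and projective with function field $K$. If $X$ is $p$-retract rational, then $H^i_{\mathrm{nr}}(K/\CC,\ZZ/p)=0$ for $i>0$. If $X$ is $p$-retract rational for all $p$, then it has an integral decomposition of the diagonal.
\end{lemma}

\begin{proof}
Let $\eta\in X(K)$ be the generic point and $x\in X(\CC)$. As $X$ is unirational, the class of $x$ in $\CH_0(X)$ does not depend on $x$. The point $\eta$ lifts to $Y(K')$ for an extension $K'/K$ of degree $d$ prime to $p$. The line joining the lift to a complex point of $Y$ gives a morphism $\PP^1_{K'}\to X_{K'}$, so $\eta=x$ in $\CH_0(X_{K'})$. Hence $d(\eta-x)=0$ in $\CH_0(X_K)$. An unramified class can be evaluated on zero-cycles \cite{Me08}. Its value at $\eta$ is the class itself and, in positive degree, its value at $x$ is zero. This proves the first claim. Under the second hypothesis $\eta=x$ in $\CH_0(X_K)$, which is equivalent to a decomposition of the diagonal \cite[Lemma 1.3]{ACP}.
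\end{proof}

\item[(C)]
Let $F\supset\CC$ be a field. We call a $G$-torsor $\xi$ over $F$ \emph{parametrized} if there are an open set $Y\subset\Aff^N$, a $G$-torsor $\cT\to Y$ and a point $y\in Y(F)$ with $\cT_y\simeq\xi$. A torsor induced from a parametrized torsor along a homomorphism is parametrized.

\begin{lemma}\label{lVersal}
Suppose that every $G$-torsor over a $p$-special field containing $\CC$ is parametrized. Then $V/G$ is $p$-retract rational for every generically free representation $V$.
\end{lemma}

\begin{proof}
Choose a dense invariant open set $V^\circ\subset V$ which is a $G$-torsor over a variety $X$. Let $F$ be a $p$-special extension of $\CC(X)$ as in (A), and let $\xi\simeq\cT_y$ be the generic fibre of $V^\circ\to X$, extended to $F$. The variety $Y'=(\cT\times V^\circ)/G$ is open in a vector bundle over $Y$, so it is covered by open subsets of affine space. It maps to $X$. The isomorphism $\cT_y\simeq\xi$ is an $F$-point of $Y'$ above the generic point of $X$, and this point is defined over a finite extension of $\CC(X)$ of degree prime to $p$.
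\end{proof}

\item[(D)]
Let $1\to C\to G\to\bar G\to1$ be a central extension with $C$ diagonalizable. The obstruction to lifting a $\bar G$-torsor $\cT$ lies in $H^2(-,C)$. A character $\chi$ of $C$ maps it to a Brauer class $\beta_\chi(\cT)$.

\begin{lemma}\label{lLift}
Let $\xi$ be a $G$-torsor over $F\supset\CC$. Suppose that the induced $\bar G$-torsor is a fibre $\cT_y$ of a $\bar G$-torsor $\cT$ over an open set $Y\subset\Aff^N$, and that all $\beta_\chi(\cT)$ vanish in $\Br(\CC(Y))$. Then $\xi$ is parametrized.
\end{lemma}

\begin{proof}
Write $C=\Gm^r\times\mu_{n_1}\times\dots\times\mu_{n_s}$, and let $R$ be the local ring of $Y$ at the image of $y$. We have $H^2(R,\mu_n)\subset H^2(R,\Gm)$ because $\mathrm{Pic}(R)=0$, and $H^2(R,\Gm)\subset\Br(\CC(Y))$ because $R$ is regular \cite{Gro}. So, after shrinking $Y$, the torsor $\cT$ lifts to $G$. The fibre of the lift at $y$ differs from $\xi$ by an element of $H^1(F,C)=\prod F^*/F^{*n_j}$. We correct this by passing to $Y\times\Gm^s$ and twisting with the Kummer torsors of the new coordinates.
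\end{proof}
\end{itemize}

\section{Divided differences for the symplectic group}\label{sDifferences}

Let $m\ge1$ and let $M$ be a $2m$-dimensional $\FF_p$-vector space with a nondegenerate alternating form. Fix a symplectic basis $e_1,f_1,\dots,e_m,f_m$, with $\langle e_i,f_i\rangle=1$. Put $k=\overline{\FF}_p$ and $S=\mathrm{Sym}(M)$. We regard $x\in M$ as the linear function $v\mapsto\langle v,x\rangle$ on $M_k=M\otimes k$, so that $S$ consists of polynomial functions on $M_k$.

For $0\ne c\in M$, let $\tau_c:S\to S[h]$ be the ring homomorphism with
\[
\tau_c(x)=x+\langle c,x\rangle h\qquad(x\in M).
\]
Thus $\tau_c(g)$ takes the value $g(v+hc)$ at $v$. Division with remainder defines operators $\partial_{c,j}:S\to S$ of degree $-j$ by
\begin{equation}\label{fDefinition}
\tau_c(g)\equiv g+\sum_{j=1}^{p-1}\partial_{c,j}(g)\,h^j \pmod{h^p-c^{p-1}h}.
\end{equation}
These are analogues, for transvections, of the divided differences of \cite{Dem}. We test them on the set
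\[
\mathcal X=\bigcup_{H\subset M\ \text{Lagrangian}}H_k\ \subset\ M_k ,
\]
which is familiar from the cohomology of extraspecial groups \cite{Qui}.

\begin{lemma}\label{lKernel}
Let $g\in S$ be homogeneous of degree $d$ with $0<d<(p-1)p^m$, and suppose that $g$ does not vanish identically on $\mathcal X$. Then some $\partial_{c,j}(g)$ does not vanish identically on $\mathcal X$.
\end{lemma}

\begin{proof}
Assume that they all vanish. By \eqref{fDefinition}, for all $v\in\mathcal X$ and $c\neq0$,
\begin{equation}\label{fDivides}
h^p-\langle v,c\rangle^{p-1}h\quad\text{divides}\quad g(v+hc)-g(v)\quad\text{in }k[h].
\end{equation}
Substituting the roots $h=\lambda\langle v,c\rangle$, $\lambda\in\FF_p$, we see that $g|_{\mathcal X}$ is invariant under all symplectic transvections, hence under $\mathrm{Sp}(M)$. Choose a Lagrangian $H$ such that $g_H=g|_{H_k}$ is nonzero. The stabilizer of $H$ maps onto $\GL(H)$, so $g_H$ is $\GL(H)$-invariant.

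Now take $c\in H$ and $v\in H_k$. Then \eqref{fDivides} says that $h^p$ divides $g(v+hc)-g(v)$, so all first derivatives of $g_H$ vanish. Thus $g_H$ is the $p$-th power of a polynomial, which is again $\GL(H)$-invariant. By Dickson's theorem \cite{Dic}, the invariants of $\GL_m(\FF_p)$ are generated in the degrees $p^m-p^i$, $0\le i<m$. Therefore $d\ge p(p^m-p^{m-1})=(p-1)p^m$, a contradiction.
\end{proof}

Let $E$ and $E'$ be the Lagrangians spanned by the $e_i$ and by the $f_i$, and put
\[
q=\prod_{x\in E\setminus0}x\;-\prod_{x\in E'\setminus0}x\ \in S .
\]

\begin{proposition}\label{pWord}
There are $r<p^m$, nonzero vectors $c_1,\dots,c_r\in M$ and indices $1\le j_1,\dots,j_r\le p-1$ such that
\[
\partial_{c_1,j_1}\cdots\partial_{c_r,j_r}(q)\in\FF_p^* .
\]
\end{proposition}

\begin{proof}
On $E_k$ the first product vanishes and the second is a product of nonzero linear forms. So $q$ does not vanish on $\mathcal X$. Its degree is $p^m-1<(p-1)p^m$. Apply Lemma \ref{lKernel} repeatedly. The degree drops at each step, and we end with a nonzero constant.
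\end{proof}

\section{Towers of norm forms}\label{sTowers}

In this section and the next, $F$ is any field containing a primitive $p$-th root of unity $\zeta$, and containing $\sqrt{-1}$ if $p=2$. For $a,b\in F^*$ let $(a,b)$ be the algebra generated by $\theta,\theta'$ with $\theta^p=a$, $\theta'^p=b$ and $\theta'\theta=\zeta\theta\theta'$. We use the same notation for its Brauer class. This class is bimultiplicative and alternating on $F^*/F^{*p}$, and it vanishes if $b$ is a norm from $F_a=F[\theta]/(\theta^p-a)$. The symbol $\{a,b\}\in K_2(F)/p$ has the same three properties; see \cite[Chapters 4 and 7]{Gi-Sza}.

\begin{definition}\label{dSystem}
A \emph{system} of length $m$ over $F$ is a homomorphism $a:M\to F^*/F^{*p}$. Its class is
\[
\alpha(a)=\sum_{i=1}^m\bigl(a(e_i),a(f_i)\bigr)\in\Br(F),
\]
and $a$ is \emph{split} if $\alpha(a)=0$. Given $0\neq c\in M$ and a nonzero norm $t$ from $F_{a(c)}$, we say that the system
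\[
a'(x)=a(x)\,t^{\langle c,x\rangle}
\]
arises from $a$ by a \emph{move along} $c$.
\end{definition}

The element $\sum e_i\wedge f_i\in\Lambda^2M$ does not depend on the symplectic basis, so neither does $\alpha(a)$. In a basis with $e_1=c$, a move multiplies $a(f_1)$ by $t$ and changes nothing else. Hence moves preserve $\alpha(a)$, and also its analogue in $K_2(F)/p$. The inverse of a move is a move.

We now put the moves into a projective family. Lift $M$ to the lattice $\tilde M$ with symplectic basis $e_i,f_i$. A \emph{family of systems} on a smooth projective $F$-variety $Z$ consists of a dense open set $Z^\circ\subset Z$ and, for each basis vector $x$, a line bundle $\cL_x$ on $Z$ with a nowhere vanishing section $s_x$ of $\cL_x^{p}$ over $Z^\circ$. Tensor products define $(\cL_x,s_x)$ for all $x\in\tilde M$. A point $z\in Z^\circ(K)$ over an extension $K/F$ then gives a system $a_z(x)=s_x(z)$ over $K$. We also get a ring homomorphism
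\[
\phi:S\to\CH^*(Z)/p,\qquad \phi(x)=c_1(\cL_x).
\]
The vector bundle
\[
\cK_x=\cO\oplus\cL_x^{-1}\oplus\dots\oplus\cL_x^{-(p-1)}
\]
is defined on all of $Z$. Over $Z^\circ$ the section $s_x:\cL_x^{-p}\to\cO$ makes it an algebra, whose fibre at $z$ is $K_{a_z(x)}$.

Let $0\ne c\in M$, and denote a lift to $\tilde M$ by the same letter. Let $\pi:Z'=\PP(\cK_c)\to Z$ be the bundle of lines in $\cK_c$, and put $h=c_1(\cO(1))$. Over $\pi^{-1}(Z^\circ)$ the norm of $\cK_c$ defines a section $\nu$ of $\cO(p)$. We obtain a family of systems on $Z'$ by setting
\[
Z'^\circ=\{\nu\neq0\},\qquad
\cL'_x=\pi^*\cL_x\otimes\cO(\langle c,x\rangle),\qquad
s'_x=\pi^*s_x\cdot\nu^{\langle c,x\rangle}.
\]
We call it the \emph{extension of $Z$ along $c$}, and write $\phi'$ for its homomorphism.

\begin{lemma}\label{lExtension}
\begin{itemize}
\item[(a)] For $z'\in Z'^\circ(K)$, the system $a_{z'}$ arises from $a_{\pi(z')}$ by a move along $c$.
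\item[(b)] If $z\in Z^\circ(F)$ and $a_z(c)\ne1$, then every $F$-point of $Z'$ above $z$ lies in $Z'^\circ$.
\item[(c)] For $g\in S$ and $1\le j\le p-1$ we have $\pi_*\bigl(\phi'(g)\,h^{p-1-j}\bigr)=\phi(\partial_{c,j}g)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds by construction. In (b) the fibre of $\cK_c$ at $z$ is a field, so no nonzero element has norm zero.

For (c), the projective bundle relation modulo $p$ is
\[
0=\prod_{i=0}^{p-1}\bigl(h-i\,\phi(c)\bigr)=h^p-\phi(c)^{p-1}h ,
\]
where we omit $\pi^*$. Since $\phi'(x)=\phi(x)+\langle c,x\rangle h$, formula \eqref{fDefinition} gives
\[
\phi'(g)=\phi(g)+\sum_{l=1}^{p-1}\phi(\partial_{c,l}g)\,h^l .
\]
Now $\pi_*(h^{p-1})=1$ and $\pi_*(h^i)=0$ for $i<p-1$. By the relation, $\pi_*(h^i)=0$ for $p\le i\le2p-3$ as well. So after multiplication by $h^{p-1-j}$ only the term $l=j$ survives.
\end{proof}

The next proposition is the only place where a splitting of the algebra is used.

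\begin{proposition}\label{pChern}
Let $F$ be $p$-special, and consider a family of systems on $Z$. Assume that
\begin{itemize}
\item[(1)] the system at the generic point of $Z$ is split;
\item[(2)] every $z\in Z(F)$ lies in $Z^\circ$, and $a_z$ is injective.
\end{itemize}
Then $\deg(\phi(q)\cdot y)=0$ in $\FF_p$ for every product $y$ of $\dim Z-(p^m-1)$ first Chern classes of line bundles.
\end{proposition}

\begin{proof}
Put $D=p^m$ and
\[
\cE=\cK_{e_1}\otimes\dots\otimes\cK_{e_m},\qquad
\cE'=\cK_{f_1}\otimes\dots\otimes\cK_{f_m},\qquad
\mathcal A=\cE\otimes\cE' .
\]
These are vector bundles on $Z$, and $\cE$, $\cE'$ are subbundles of $\mathcal A$ of rank $D$. Modulo $p$ the total Chern class of $\cE$ is $\prod_{x\in E}(1-\phi(x))$, and similarly for $\cE'$. Hence
\begin{equation}\label{fChern}
c_{D-1}(\cE)-c_{D-1}(\cE')=\phi(q).
\end{equation}
Over $Z^\circ$ we make $\mathcal A$ an algebra with subalgebras $\cE$ and $\cE'$, by requiring $\theta'\theta=\zeta^{\delta_{ij}}\theta\theta'$ for local sections $\theta$ of $\cL_{e_i}^{-1}$ and $\theta'$ of $\cL_{f_j}^{-1}$. Its fibre at $z$ is $\bigotimes_i(a_z(e_i),a_z(f_i))$.

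By (1) the generic fibre of $\mathcal A$ is an algebra of $D\times D$ matrices, so it has a left ideal of codimension $D$. This ideal defines a rational section of the Grassmann bundle of rank $D$ quotients of $\mathcal A$. Let $\tilde Z$ be the closure of the section. Then $\sigma:\tilde Z\to Z$ is projective and birational, and on $\tilde Z$ we have a quotient bundle $\sigma^*\mathcal A\to\mathcal Q$ of rank $D$. Being a left ideal is a closed condition, so the kernel is a left ideal at every point of $\sigma^{-1}(Z^\circ)$.

Let $\Sigma\subset\tilde Z$ be the closed set where at least one of the maps
\[
\sigma^*\cE\to\mathcal Q,\qquad\sigma^*\cE'\to\mathcal Q
\]
is not an isomorphism. We claim that $\Sigma(F)=\emptyset$. Indeed, an $F$-point of $\tilde Z$ lies above some $z\in Z(F)$. By (2) and Kummer theory, $\cE_z$ and $\cE'_z$ are fields. A proper left ideal of $\mathcal A_z$ contains no unit, so it meets these fields trivially. Both maps are therefore injective at this point, hence bijective.

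By (A), all closed points of $\Sigma$ have degree divisible by $p$. On $\tilde Z\setminus\Sigma$ the bundles $\sigma^*\cE$ and $\sigma^*\cE'$ are isomorphic. By the localization sequence \cite[Proposition 1.8]{Ful}, the zero-cycle class
\[
\bigl(c_{D-1}(\sigma^*\cE)-c_{D-1}(\sigma^*\cE')\bigr)\cdot\sigma^*y\cap[\tilde Z]
\]
comes from $\Sigma$, so its degree is divisible by $p$. We conclude by the projection formula and \eqref{fChern}.
\end{proof}

\section{A chain lemma for relations of arbitrary length}\label{sChain}

\begin{theorem}\label{tB}
Let $F$ be $p$-special and let $a$ be a split system of length $m\ge1$ over $F$. Then fewer than $p^m$ moves transform $a$ into a system $a'$ which is not injective. In other words, $a'(e_1)=1$ for a suitable symplectic basis of $M$.
\end{theorem}

\begin{proof}
Take $c_i$ and $j_i$, $1\le i\le r$, from Proposition \ref{pWord}. Suppose that every system which arises from $a$ by at most $r$ moves is injective.

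Regard $a$ as a family on $Z_0=\mathrm{Spec}\,F$, and let $Z_i$ be the extension of $Z_{i-1}$ along $c_i$. By Lemma \ref{lExtension}(a),(b) and induction on $i$, every $F$-point $z$ of $Z_i$ lies in $Z_i^\circ$, and $a_z$ arises from $a$ by $i$ moves. So $a_z$ is injective. Lemma \ref{lExtension}(a), applied over the function field of $Z_r$, shows that the generic system on $Z_r$ is split. Thus $Z_r$ satisfies both hypotheses of Proposition \ref{pChern}.

Let $h_i$ be the hyperplane class of $Z_i\to Z_{i-1}$, pulled back to $Z_r$. Pushing down the tower one step at a time with Lemma \ref{lExtension}(c), we find
\[
\deg\Bigl(\phi(q)\prod_{i=1}^r h_i^{\,p-1-j_i}\Bigr)=\partial_{c_1,j_1}\cdots\partial_{c_r,j_r}(q)\neq0 .
\]
This contradicts Proposition \ref{pChern}.
\end{proof}

\begin{remark}\label{rExample}
For $m=1$ we have $q=f_1^{p-1}-e_1^{p-1}$ and $\partial_{e_1,p-1}(q)=1$. The tower is a single $\PP^{p-1}$, and one move suffices, as the norm criterion for a split symbol algebra predicts. In general the directions $c_1,\dots,c_r$ depend only on $p$ and $m$.
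\end{remark}

\begin{remark}\label{rMS}
Theorem \ref{tB} implies that $K_2(F)/p\to\Br(F)$ is injective for every field $F$ as in Section \ref{sTowers}. By a transfer argument one may assume that $F$ is $p$-special. An element of the kernel is given by a split system, moves do not change the element, and a system with $a(e_1)=1$ can be shortened. This is of course part of the theorem of Merkurjev and Suslin \cite{Me-Su}, but the argument uses neither Hilbert's Theorem 90 for $K_2$ nor higher $K$-theory. For $p=2$, a different elementary proof is in \cite{Me06}.
\end{remark}

\begin{corollary}\label{cParametrize}
Let $F\supset\CC$ be $p$-special and let $a$ be a split system over $F$. Then there are an open set $Y\subset\Aff^N_\CC$, a homomorphism $\tilde a:M\to\cO(Y)^*/\cO(Y)^{*p}$ which is split over $\CC(Y)$, and a point $y\in Y(F)$ at which $\tilde a$ takes the value $a$.
\end{corollary}

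\begin{proof}
The assertion is preserved by moves. Indeed, suppose that it holds for $a$, and consider a move along $c$. Represent $\tilde a(c)$ by a unit $w$ on $Y$, and let $\nu$ be the norm of $u_0+u_1\theta+\dots+u_{p-1}\theta^{p-1}$, where $\theta^p=w$ and the $u_i$ are new coordinates. Replace $Y$ by $\{\nu\ne0\}\subset Y\times\Aff^p$, and $\tilde a(x)$ by $\tilde a(x)\nu^{\langle c,x\rangle}$. The new system is split, and it takes the required value at a suitable $F$-point above $y$.

We now use induction on $m$, the case $m=0$ being empty. Moves are reversible, so by Theorem \ref{tB} we may assume that $a(e_1)=1$. The restriction of $a$ to the span of $e_2,f_2,\dots,e_m,f_m$ is then split, and the induction hypothesis applies to it. Put $\tilde a(e_1)=1$ and let $\tilde a(f_1)$ be a new invertible coordinate.
\end{proof}

\section{Retract rationality at $p$}\label{sMain}

We can now turn to the quotients themselves.

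\begin{theorem}\label{tA}
Let $V$ be a generically free representation of $G$. Then $V/G$ is $p$-retract rational in each of the following two cases.
\begin{itemize}
\item[(I)] $G$ is finite, and the commutator subgroup of a Sylow $p$-subgroup has order at most $p$.
\item[(II)] $G$ is connected, and a Levi subgroup $L$ of $G$ satisfies:
\begin{itemize}
\item[(i)] the Sylow $p$-subgroup of the centre of $[L,L]$ is cyclic;
\item[(ii)] $p^2\nmid n$ for every simple factor of type $A_{n-1}$;
\item[(iii)] for the simple factors not of type $A$, we have $p\ge3$ in types $B$, $C$, $D$, $G_2$, and $p\ge5$ in types $F_4$, $E_6$, $E_7$, and $p\geq7$ in type $E_8$.
\end{itemize}
\end{itemize}
\end{theorem}

By Schur's lemma, condition (i) holds for every $p$ if $L$ has a faithful irreducible representation. Some restriction on the Sylow subgroup is needed in (I), by Saltman's examples \cite{Sa84a}. We first treat the two basic cases. In both lemmas, $F\supset\CC$ is a $p$-special field.

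\begin{lemma}\label{lFinite}
Let $P$ be a finite $p$-group with $|[P,P]|\le p$. Then every $P$-torsor $\xi$ over $F$ is parametrized.
\end{lemma}

\begin{proof}
Let $C$ be the centre of $P$ and $A=P/C$. If $A$ is trivial, Lemma \ref{lLift} applies at once. Otherwise $[P,P]$ is central of order $p$. So $A$ is elementary abelian, and the commutator is a nondegenerate alternating form on it. An $A$-torsor over a field containing $\CC$ is a system $a$ on the dual space $M=\mathrm{Hom}(A,\mu_p)$.

A central extension of $A$ by $\Gm$ is determined by its commutator form, that is, $H^2(A,\CC^*)\simeq\Lambda^2M$. The obstruction to lifting $a$ to the extension $x\wedge x'$ is the symbol $(a(x),a(x'))$, up to a fixed sign. Therefore $\beta_\chi(a)=k(\chi)\,\alpha(a)$ for each character $\chi$ of $C$, where $k(\chi)\in\FF_p$ depends only on $\chi$ and is nonzero if $\chi$ is nontrivial on $[P,P]$.

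Thus the system induced by $\xi$ is split. Corollary \ref{cParametrize} extends it to an $A$-torsor over an open subset $Y$ of affine space, all of whose classes $\beta_\chi$ vanish over $\CC(Y)$. Apply Lemma \ref{lLift}.
\end{proof}

\begin{lemma}\label{lReductive}
Let $L$ be a connected reductive group satisfying {\rm(i)--(iii)}. Then every $L$-torsor $\xi$ over $F$ is parametrized.
\end{lemma}

\begin{proof}
Let $C$ be the centre of $L$, and write $L/C=\prod\bar L_i$ with $\bar L_i$ simple and adjoint. Let $\xi_i$ be the induced $\bar L_i$-torsor, and let $I$ be the set of indices with $\bar L_i=\PGL_{n_i}$ and $p\mid n_i$.

For $i\notin I$ the torsor $\xi_i$ is trivial. Indeed, by (iii), $p$ is not a torsion prime of $\bar L_i$. By Grothendieck's theorem \cite[Theorem 1.1]{Tot}, $\xi_i$ then splits over an extension of degree prime to $p$, and $F$ has no such proper extension.

For $i\in I$ the torsor $\xi_i$ is a central simple algebra of degree $n_i$ whose index is a power of $p$. By (ii) it is a matrix algebra over an algebra $D_i$ of degree $p$. Extensions of $F$ of degree $p$ are cyclic, so $D_i\simeq(a_i,b_i)$ for some $a_i,b_i\in F^*$.

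A character $\chi$ of $C$ restricts to the centre of each $\SL_{n_i}$, $i\in I$, as an integer $k_i(\chi)$ modulo $n_i$. Consider any $L/C$-torsor whose components are trivial for $i\notin I$ and are matrix algebras over symbol algebras $\tilde D_i$ of degree $p$ for $i\in I$. Its obstruction classes are
\begin{equation}\label{fObstruction}
\beta_\chi=\sum_{i\in I}k_i(\chi)\,[\tilde D_i].
\end{equation}
The homomorphism $\chi\mapsto(k_i(\chi)\bmod p)_{i\in I}$ factors through the character group of the centre of $[L,L]$. By (i), its image is spanned by a single vector $(k_i)\in\FF_p^I$. Put $I'=\{i\in I: k_i\ne0\}$. Since $\xi$ is an $L$-torsor, \eqref{fObstruction} gives
\[
\sum_{i\in I'}\bigl(a_i^{k_i},b_i\bigr)=0 .
\]
By Corollary \ref{cParametrize}, and because $k_i$ is invertible modulo $p$, there are units $\tilde a_i,\tilde b_i$, $i\in I'$, on an open subset $Y$ of affine space which satisfy the same relation over $\CC(Y)$ and take the values $a_i,b_i$ modulo $p$-th powers at an $F$-point. For $i\in I\setminus I'$ we adjoin new invertible coordinates $\tilde a_i,\tilde b_i$.

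Now take the Azumaya algebras $\mathrm{Mat}_{n_i/p}\bigl((\tilde a_i,\tilde b_i)\bigr)$ for $i\in I$, and the trivial torsors for $i\notin I$. They form an $L/C$-torsor with $(\xi_i)$ as a fibre. By \eqref{fObstruction} all its classes $\beta_\chi$ vanish at the generic point. Apply Lemma \ref{lLift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
By Lemma \ref{lVersal} it suffices to show that every $G$-torsor over a $p$-special field $F\supset\CC$ is parametrized. In case (I) the absolute Galois group of $F$ is a pro-$p$ group. So the torsor is induced from a Sylow $p$-subgroup, and Lemma \ref{lFinite} applies. In case (II) the torsor is induced from $L$, because torsors under unipotent groups over fields of characteristic zero are trivial. So Lemma \ref{lReductive} applies.
\end{proof}

\begin{corollary}\label{cDiagonal}
Let $V$ be a generically free representation of $G$. Suppose that either
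\begin{itemize}
\item[(a)] $G$ is finite and each of its Sylow subgroups is abelian or extraspecial; or
\item[(b)] $G$ is connected, $V$ is irreducible, and every simple factor of $G$ has type $A_{n-1}$ with $n$ squarefree.
\end{itemize}
Then every smooth projective model of $V/G$ has an integral decomposition of the diagonal, and $H^i_{\mathrm{nr}}(\CC(V)^G/\CC,\ZZ/p)=0$ for all $i>0$ and all primes $p$.
\end{corollary}

\begin{proof}
In (b) the group $G$ is reductive and its centre consists of scalars. So in both cases Theorem \ref{tA} applies to every prime, and we conclude by Lemma \ref{lDiagonal}.
\end{proof}

Case (b) allows any number of factors. For squarefree $n_i$ it covers the spaces of tensors $\CC^{n_1}\otimes\dots\otimes\CC^{n_m}$, and the spaces of forms of any multidegree on $\prod\PP^{n_i-1}$, whenever the image of $\prod\GL_{n_i}(\CC)$ acts generically freely.

\begin{corollary}\label{cDetection}
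Let $G$ be as in case {\rm(I)} of Theorem \ref{tA}. A cohomological invariant of $G$ over $\CC$ with coefficients in $\ZZ/p$ is zero if its restriction to every abelian subgroup is zero.
\end{corollary}

\begin{proof}
Every torsor reduces to a Sylow $p$-subgroup over an extension of degree prime to $p$, so we may assume that $G$ is a $p$-group. The hypothesis on $G$ passes to subgroups. We use induction on the degree $d$ of the invariant $u$; for $d=0$ there is nothing to prove.

Let $K\supset\CC$ be a field. Every $G$-torsor over $K((t))$ is the product of the Kummer torsor of $t$ under a cyclic subgroup $\langle g\rangle$ and a torsor $\xi$ over $K$ under the centralizer of $g$. As a function of $\xi$, the residue of $u$ on this product is an invariant of the centralizer of degree $d-1$. It vanishes on abelian subgroups, since each of them generates an abelian group together with $g$. By induction it is zero. So the value of $u$ on the generic torsor over $\CC(V)^G$ is unramified. It vanishes by Theorem \ref{tA} and Lemma \ref{lDiagonal}, and then $u=0$ by \cite[Part I, Theorem 12.3]{GMS}.
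\end{proof}

\begin{remark}\label{rOpen}
Proposition \ref{pChern} only yields information modulo $p$, and we do not know whether the extension of degree prime to $p$ in Theorem \ref{tB} can be avoided. If it can, the proof of Lemma \ref{lFinite} shows that the invariant fields of extraspecial groups are retract rational. Nor do we know an analogue of Theorem \ref{tB} for symbols of degree $p^2$. There the Chern classes in \eqref{fChern} become Frobenius powers, whose degree is in general too large for the argument of Lemma \ref{lKernel}.
\end{remark}

\end{document}
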